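\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=80pt]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ii}{\mathrm i}
\newcommand{\Aff}{\mathrm{Aff}}
\newcommand{\vungoc}{V\~u Ng\d{o}c}

\begin{document}

\title{The classification of semitoric systems in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Pelayo and \vungoc\ classified simple semitoric integrable systems on four-manifolds. We classify semitoric systems in every dimension, simple or not, by giving a complete list of invariants and determining which lists occur. The polygon, height, Taylor series and twisting index invariants all generalize, but from dimension six on they no longer suffice. One further invariant is needed. It records how families of focus-focus orbits wind around each other.

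The first half of the paper solves the underlying semiglobal problem in greater generality. We give the symplectic classification of neighborhoods of all compact fibers with only elliptic and focus-focus components, with no non-splitting condition. Such a fiber is described by a tiling of a flat torus by parallelotopes, and its neighborhood is an explicit symplectic quotient. The second half derives the global classification.
\end{abstract}

\maketitle

\section{Introduction}

An integrable system on a symplectic manifold of dimension $2n$ consists of $n$ Poisson commuting functions which are independent almost everywhere. If they generate an effective action of an $n$-torus, the system is toric, and by Delzant's theorem~\cite{De} a compact toric system is determined by a polytope. The next case is that of an $(n-1)$-torus. Such a system is called \emph{semitoric} if the momentum map of the torus is proper and all singular points are non-degenerate and free of hyperbolic components. Semitoric systems can have focus-focus singularities, which bring both monodromy and continuous moduli.

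In dimension four, Pelayo \& \vungoc~\cite{PV09,PV11} classified simple semitoric systems by five invariants, building on~\cite{V03,V07}. Palmer \& Pelayo \& Tang~\cite{PPT} removed the simplicity assumption, using the classification of multiply pinched fibers by Pelayo \& Tang~\cite{PT}. For four dimensional almost-toric systems, see Symington~\cite{Sy} and Tang~\cite{Ta}.

The extension to higher dimensions is part of the program laid out in~\cite{PV12}. Wacheux~\cite{Wa13,Wa} began the study of these systems and found the logarithmic behavior of the action near a fiber with one focus-focus orbit. Ratiu \& Wacheux \& Zung~\cite{RWZ} studied convexity. Sepe \& Tolman~\cite{ST} proved that the fibers are connected, as a step towards a classification. Alonso \& Hohloch \& Palmer~\cite{AHP} reformulated the twisting index with such extensions in mind, and predicted that a similar invariant would appear in them. To our knowledge, no complete list of invariants has been known in any dimension above four.

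Two things change when $n>2$. First, the focus-focus values form sheets of codimension two. These can meet along complicated closed sets, and for $n\geq4$ they can cross transversally. Second, no semiglobal symplectic classification is available. Under the \emph{non-splitting condition}, singular fibers are understood topologically as almost direct products, by Zung~\cite{Z96} and Izosimov~\cite{Iz}. But that description fails already in the smooth category, by Bolsinov \& Izosimov~\cite{BI}, and the condition itself fails where two sheets cross.

This paper makes three contributions:
\begin{enumerate}
\item It classifies semitoric systems in all dimensions (Theorem~\ref{thm:main}).
\item It shows that a new global invariant is needed (Theorem~\ref{thm:linking}).
\item It classifies neighborhoods of all compact fibers without hyperbolic or degenerate points, whether or not the system is semitoric (Theorem~\ref{thm:fibers}).
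\end{enumerate}

\subsection{Main results}

\begin{theorem}\label{thm:main}
Let $n\geq2$. A semitoric system of dimension $2n$ has the following invariants:
\begin{enumerate}
\item the \emph{polytope invariant}: a convex polyhedral set $P\subset\R^{n-1}\times\R$ and a family of hyperplane sections $W_r$ of its projection to $\R^{n-1}$, one for each connected family of focus-focus orbits;
\item the \emph{height invariant}: a function on each $W_r$, whose graph $\Gamma_r\subset P$ is the corresponding sheet of focus-focus values;
\item the \emph{Taylor series invariant}: an infinite jet along each $\Gamma_r$, which includes the twisting index;
\item the \emph{linking invariant}: locally constant functions $\kappa_{rs}\colon\Gamma_r\cap\Gamma_s\to\Z+\frac12$, taken modulo $\kappa_{rs}\mapsto\kappa_{rs}+n_s-n_r$ with $n_r\in\Z$.
\end{enumerate}
Two semitoric systems are isomorphic if and only if these invariants agree. The lists which occur are exactly those of Definition~\ref{def:list}.
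\end{theorem}

Theorem~\ref{thm:main} is proved in Section~\ref{ss:classification}. If the sheets are disjoint, then (4) is void and (3) is a power series in two variables whose coefficients are functions on $W_r$; see Proposition~\ref{prop:series}. For $n=2$ the linking invariant is the cyclic order of the pinch points on each fiber, and we recover the theorems of~\cite{PV09,PV11,PPT}. For $n\geq3$ it carries more information. Put $\Gamma=\bigcup_r\Gamma_r$. Cohomology always means \v Cech cohomology.

\begin{theorem}\label{thm:linking}
Fix the invariants (1)--(3), with labelled sheets, and fix the cyclic order of the focus-focus orbits on every fiber. If some system has these data, then the label-preserving isomorphism classes of such systems form a torsor under $H^1(\Gamma;\Z)$. There are infinitely many pairwise non-isomorphic compact semitoric systems of dimension six which share (1)--(3) and are isomorphic over a neighborhood of $\Gamma$.
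\end{theorem}

Theorem~\ref{thm:linking} is proved in Section~\ref{sec:family}. For comparison, in dimension four the twisting index ranges over a torsor under $H^0(\Gamma;\Z)$ once the other four invariants are fixed.

Both theorems rest on the following result, proved in Section~\ref{ss:fibers}. It assumes no torus action and allows any number of focus-focus components at each point.

\begin{theorem}\label{thm:fibers}
Let $B$ be an $n$-manifold with corners and $b_0\in B$. Germs at $b_0$ of almost-toric fibrations over $B$ are classified, up to symplectomorphism over the identity of $B$, by:
\begin{enumerate}
\item the lattice of smooth periods, of some rank $n-k$;
\item a tiling of a flat $k$-torus by parallelotopes, whose cells correspond to the orbits in the fiber over $b_0$;
\item a complex function for each zone of the tiling, up to signs and flat functions;
\item the remaining $k$ periods, which have logarithmic singularities.
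\end{enumerate}
The data which occur are exactly those of Definition~\ref{def:datum}. Each is realized by the symplectic quotient constructed in Section~\ref{ss:model}.
\end{theorem}

Several ideas in the proofs come from elsewhere. The model is a real symplectic version of Mumford's construction of degenerating abelian varieties~\cite{Mu}, written as a quotient in the manner of~\cite{De}. Its holomorphic relatives are the hypertoric Hitchin systems of Hausel and Proudfoot (see~\cite{MW}) and the varieties attached to zonotopal tilings by Arbo \& Proudfoot~\cite{AP}. The fans in Proposition~\ref{prop:tiling} are obtained as in Zung \& Minh~\cite{ZM}. The treatment of flat functions follows \vungoc~\cite{V03}, and the sheaf-theoretic gluing follows Duistermaat~\cite{Du} and Zung~\cite{Z03}. The linking invariant is similar in spirit to the paintings of Karshon \& Tolman~\cite{KT}.

\subsection{Impact and future applications}

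Theorem~\ref{thm:main} reduces the construction of semitoric systems in any dimension to the choice of a decorated polytope. Theorem~\ref{thm:fibers} also yields a global classification of almost-toric fibrations in every dimension, in cohomological terms (Corollary~\ref{cor:global}). Hyperbolic and degenerate singularities are not treated here.

\subsubsection*{Structure of the article}
Section~\ref{sec:prelim} fixes the notation. Section~\ref{sec:fibers} classifies almost-toric fibers. Section~\ref{sec:semitoric} constructs the semitoric invariants and proves the classification. Section~\ref{sec:family} computes the linking invariant for a family in dimension six.

\section{Preliminaries}\label{sec:prelim}

\subsection{Singular points}

Hamiltonian vector fields are defined by $\omega(\mathcal X_f,\cdot)=-df$. We use three blocks:
\begin{itemize}
\item \emph{regular}: $\R^2$ with the form $dy\wedge d\eta$ and the function $y$;
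\item \emph{elliptic}: $\C$ with its standard form and the function $I=|w|^2/2$;
\item \emph{focus-focus}: $\C^2$ with the form $\operatorname{Re}(dp\wedge dq)$ and the real functions $l,j$ defined by $z=pq=\ii l-j$.
\end{itemize}
A \emph{standard model} $X\to\R^d\times[0,\infty)^e\times\C^f$ is a product of such blocks.

\begin{theorem}[Eliasson~\cite{El}; see also~\cite{MZ,VW}]\label{thm:eliasson}
Near a non-degenerate point without hyperbolic components, an integrable system is equivalent to a standard model near its origin, by a local symplectomorphism and a local diffeomorphism of $\R^n$.
\end{theorem}

See~\cite{KO} for a discussion of the literature on this theorem. We use non-degeneracy only through this normal form, which may be taken as its definition.

\begin{definition}
An \emph{almost-toric fibration} is a proper surjection $F\colon(M,\omega)\to B$ with connected fibers onto a manifold with corners, which near each point of $M$ is a standard model near its origin, in suitable symplectic coordinates and a suitable chart of $B$.
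\end{definition}

Suppose that an integrable system has a proper momentum map and only singular points as in Theorem~\ref{thm:eliasson}. Cover a component of a fiber by finitely many polydiscs in standard models. On each of them the momentum map has connected fibers and is open onto a corner. Two polydiscs which meet on the component therefore have the same germ of image, and they meet in every nearby fiber. So the components of the fibers form an almost-toric fibration. If the fibers are connected, its base is the image of the momentum map.

\subsection{Translations}

In an almost-toric fibration or a standard model, a covector $\eta\in T_b^*B$ acts on the fiber over $b$ by the time-one flow of any function on $B$ with differential $\eta$ at $b$. \emph{Orbits} are orbits of this action. A one-form $\alpha$ thus acts by a \emph{translation} $m\mapsto\alpha\cdot m$, which is symplectic exactly when $\alpha$ is closed. A \emph{period} is a closed one-form that acts trivially. A \emph{morphism} is a local symplectomorphism over the identity of $B$; it commutes with translations. Regular fibers are single orbits, and their union is dense.

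In a focus-focus block, for $g\in\C^*$, the covector
\[
\eta_g=\arg g\,dl+\log|g|\,dj
\]
acts by $(p,q)\mapsto(gp,g^{-1}q)$. Using the principal logarithm, put
\begin{equation}\label{eq:psi}
\psi(z)=\operatorname{Re}(z\log z-z),\qquad\text{so that}\qquad d\psi=-\arg z\,dl-\log|z|\,dj .
\end{equation}
Modulo $2\pi\Z\,dl$, the form $d\psi=\eta_{1/z}$ is smooth on $\{z\neq0\}$, and it carries the section $(z,1)$ to the section $(1,z)$. The function $\psi$ is continuous, even in $l$, and smooth off the ray $\{l=0,\ j\geq0\}$. Writing $l^+=\max(l,0)$,
\begin{equation}\label{eq:kink}
\psi+2\pi l^+\ \text{ is smooth across }\{l=0,\ j>0\}.
\end{equation}

A smooth function is \emph{flat} along a set if it vanishes there with all its derivatives. Let $u$ be flat along $\{z=0\}$. Its product with any function whose derivatives are bounded by powers of $1/|z|$ is again smooth and flat. For real $u$ this applies to
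\begin{equation}\label{eq:flat}
\psi(z-u)-\psi(z)=-u\int_0^1\log|z-su|\,ds .
\end{equation}

\begin{lemma}\label{lem:extend}
Let $X$ be a standard model, and let $M\to B$ be a Hausdorff fibration which is locally standard and has complete flows.
\begin{enumerate}
\item[(a)] A germ at the origin of a morphism $X\to M$ extends to all of $X$ over a neighborhood of the origin of the base.
\item[(b)] Suppose that $X$ has no focus-focus block. If two morphisms $\chi,\chi'\colon X\to M$ satisfy $\chi'(0)=\chi(\xi)$, then $\chi'=\alpha\cdot\chi$ for a germ of a smooth closed one-form $\alpha$ with $\alpha\cdot0=\xi$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $\chi$ be defined on a polydisc $D$. For $\xi\in D$, the set of covectors $\eta$ with $\eta\cdot\xi\in D$ is convex, so $\chi(\eta\cdot\xi)=\eta\cdot\chi(\xi)$ for all of them. Every orbit over the image of $D$ meets $D$. Hence the same formula, for arbitrary $\eta$, defines the extension.

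(b) After a constant translation we may assume $\xi=0$. The germ $\chi^{-1}\chi'$ commutes with the flows, so it is determined by its restriction to $\{\eta=0,\ w\in\R^e\}$. There its $\eta$-components are even in each $w_i$. Its $w_i$-component is odd in $w_i$, even in the others, and of modulus $|w_i|$. By Whitney's theorem on even functions, these components have the form $\beta_m(y,I)$ and $w_i\exp(\ii\gamma_i(y,I))$ with $\beta_m,\gamma_i$ smooth. So the germ is translation by $\alpha=\sum\beta_m\,dy_m+\sum\gamma_i\,dI_i$, which must be closed. The fibers of $X$ are single orbits, so $\chi'=\alpha\cdot\chi$ on whole fibers.
\end{proof}

\subsection{Gluing}

We use the basic facts on abelian gerbes in the following form; see~\cite[Chapter~5]{Br}.

\begin{lemma}\label{lem:glue}
Consider a class of objects over the open subsets of a paracompact space $U$, which can be restricted and glued. Suppose that objects exist locally, that any two are locally isomorphic, and that their automorphism sheaves are identified, compatibly with isomorphisms, with one abelian sheaf $\mathcal A$. Then there is a class in $H^2(U,\mathcal A)$ which vanishes exactly when a global object exists. In that case the isomorphism classes of global objects form a torsor under $H^1(U,\mathcal A)$. Both statements are compatible with restriction to open subsets.
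\end{lemma}

\section{Almost-toric fibers}\label{sec:fibers}

Let $F\colon M\to B$ be an almost-toric fibration, $b_0\in B$ and $M_0=F^{-1}(b_0)$. In this section we work over a connected neighborhood $U$ of $b_0$, which we shrink finitely many times. By compactness and the normal form, $M_0$ has finitely many orbits. Those without focus-focus blocks are open in $M_0$, and we call them \emph{open orbits}.

\subsection{The period lattice}

Let $\Lambda$ be the group of germs of periods at $b_0$.

\begin{lemma}\label{lem:periods}
\mbox{}
\begin{enumerate}
\item[(a)] Evaluation at $b_0$ embeds $\Lambda$ as a discrete subgroup of $T^*_{b_0}B$.
\item[(b)] For a normal form at any point of $M_0$, with elliptic functions $I_i$ and focus-focus functions $z_r=\ii l_r-j_r$, the forms $2\pi\,dI_i$ and $2\pi\,dl_r$ are part of a basis of $\Lambda$. The $I_i$ are the same for all normal forms along $M_0$.
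\item[(c)] The stabilizer of an open orbit is $\Lambda+\sum_i\R\,dI_i$.
\item[(d)] The classes $v_r$ of the covectors $dj_r(b_0)$ in $V:=T^*_{b_0}B/(\Lambda\otimes\R)$ are linearly independent.
\end{enumerate}
\end{lemma}

By (a), $\Lambda$ has a basis $2\pi\,dx_1,\dots,2\pi\,dx_{n-k}$ which is independent at $b_0$, and $\dim V=k$. The functions $x_i$ generate an action of a torus $T$. By (c), $V$ acts simply transitively on $C/T$ for every open orbit $C$.

\begin{proof}
Extend the normal form to a morphism $\chi\colon X\to M$ by Lemma~\ref{lem:extend}.

(a) Let $\alpha\in\Lambda$ with $\alpha(b_0)$ small. Since $\chi$ is injective near the origin, $\alpha$ fixes all points of $X$ near the origin. Over regular values it is then an integer combination of the $2\pi\,dI_i$ and $2\pi\,dl_r$. Being small, it vanishes.

(b) These forms act trivially on the image of $\chi$. That image contains all regular fibers over $U$, so they are periods. A real combination of them acts on $X$ by a rotation, which is trivial near the origin only if the coefficients are integers. So they span a primitive sublattice. Finally, $I_i$ vanishes on a facet of $B$, and $2\pi\,dI_i$ is the primitive element of $\Lambda$ which is inward conormal to that facet. This determines $I_i$.

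(c) Let $\chi$ be centered on the open orbit, and suppose $\chi(\eta\cdot0)=\chi(0)$. Lemma~\ref{lem:extend}(b) gives a closed form $\alpha$ with $\alpha\cdot\chi=\chi$ and $\alpha\cdot0=\eta\cdot0$. So $\alpha\in\Lambda$ and $\eta-\alpha(b_0)\in\sum_i\R\,dI_i$.

(d) If $\sum c_rv_r=0$, the flow of $\sum c_rj_r$ fixes every point of the Hausdorff space $M_0/T$. Take a point of the central fiber of $X$ with $(p_r,q_r)=(0,1)$ for $c_r\geq0$ and $(p_r,q_r)=(1,0)$ for $c_r<0$. It lies in an open orbit. If $c\neq0$, it converges under the flow to a point with a focus-focus block, a contradiction.
\end{proof}

\subsection{Charts}

A \emph{nodal function} is a germ $z=\ii l-j$ with $z(b_0)=0$ and $2\pi\,dl\in\Lambda$. A family $(z_r)_{r\in J}$ of nodal functions is \emph{unimodular} if the $2\pi\,dI_i$ and $2\pi\,dl_r$ are part of a basis of $\Lambda$ and the classes $v_r\in V$ of the $dj_r(b_0)$ are independent. For such a family put
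\begin{equation}\label{eq:XJ}
X_J=\frac{\big\{(b,\eta,w,p,q)\in (T^*U/\Lambda)\times\C^e\times(\C^2)^J:\ |w_i|^2=2I_i(b),\ p_rq_r=z_r(b)\big\}}{(S^1)^e\times(\C^*)^J}.
\end{equation}
This is a symplectic reduction, in which $U$ is first extended beyond its corner. The form on $T^*U$ is the one for which translations are fiberwise additions. The group acts by the flows of the constraints; in particular $g\in\C^*$ acts by $(\eta,p,q)\mapsto(\eta-\eta_g,gp,g^{-1}q)$. By unimodularity, the action on the $\eta$-component is already free and proper.

Completing $(I,z)$ to coordinates on $U$ identifies $X_J$ with the quotient of a standard model by $\Lambda$. So for each orbit $O\subset M_0$ there is a morphism $X_J\to M$ which maps the orbit $\{p=q=0\}$ over $b_0$ onto $O$. We call it a \emph{chart centered on $O$}.

The orbits of $X_J$ over $b_0$ correspond to the faces of the cube $[0,1]^J$. The $r$-th factor of the face is $\{0\}$ if $q_r\neq0$, is $\{1\}$ if $p_r\neq0$, and is $[0,1]$ if $p_r=q_r=0$. Normalizing the nonzero coordinates to $1$ restricts a chart to a chart for each face. For a vertex $\epsilon$ this gives an open embedding $\iota_\epsilon\colon X_\emptyset\to X_J$. Over regular values it is bijective, and by~\eqref{eq:psi}
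\begin{equation}\label{eq:iota}
\iota_\epsilon=\Big(\sum_r\epsilon_r\,d\psi(z_r)\Big)\cdot\iota_0 .
\end{equation}

Call two nodal functions $z,z'$ \emph{equivalent} if $l'=\pm l$ and one of $\pm j'-j$ is flat along $\{z=0\}$.

\begin{lemma}\label{lem:change}
Replacing the $z_r$ by equivalent functions gives a fibration isomorphic to $X_J$.
\end{lemma}

\begin{proof}
We change one block and omit its index. The symplectic maps $(p,q)\mapsto(\bar p,\bar q)$ and $(p,q)\mapsto(q,-p)$ realize the sign changes. Now let $l'=l$ and $j'=j+u$ with $u$ flat. Consider
\[
[\eta,p,q]\longmapsto\big[\eta+\log|q|\,du,\ (1-u/z)\,p,\ q\big].
\]
This map is smooth, since the pullback of $u$ is flat along $\{pq=0\}$. Over regular values it equals $\iota_0'\circ\iota_0^{-1}$, so by density it is well defined and symplectic. Its inverse has the same form.
\end{proof}

\begin{lemma}\label{lem:unique}
Two charts centered on the same orbit have, after renumbering, equivalent nodal functions. They differ by the isomorphisms of Lemma~\ref{lem:change} and a translation.
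\end{lemma}

\begin{proof}
Let $\chi\colon X_J\to M$ and $\chi'\colon X_{J'}\to M$ be the charts. By Lemma~\ref{lem:extend}(a), a germ of $\chi'^{-1}\chi$ at a point of the central orbit extends to a morphism $\varphi\colon X_J\to X_{J'}$ with $\chi'\varphi=\chi$. It matches the branches $\{p_r=q_r=0\}$ of the focus-focus loci. So after renumbering, $z_r$ and $z_r'$ have the same zero set. Thus $dl_r'$ and $dj_r'$ are combinations of $dl_r$ and $dj_r$ at $b_0$. By unimodularity, $l'_r=\pm l_r$ and $v'_r$ is a nonzero multiple of $v_r$. After sign changes, $l_r'=l_r$ and this multiple is positive.

The open orbit $\epsilon$ is the only one whose points converge to the central orbit, modulo $T$, under the flow of $\sum_r(-1)^{\epsilon_r}v_r$. Hence $\varphi$ preserves the labels $\epsilon$. By Lemma~\ref{lem:extend}(b), $\varphi\iota_\epsilon=\alpha_\epsilon\cdot\iota'_\epsilon$ with $\alpha_\epsilon$ smooth and closed. Comparing adjacent vertices in~\eqref{eq:iota} shows that $d\psi(z_r')-d\psi(z_r)$ is smooth modulo $\Lambda$.

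Drop the index $r$. Choose coordinates on $U$ which include $j$ and functions $x_1=l,x_2,\dots,x_{n-k}$ generating $\Lambda$. Fix all coordinates except $l,j$, and write $j'=g(l,j)$. Evaluating on $\partial_j$, we find that
\[
E=\log|z|-(\partial_jg)\log|z'|
\]
extends smoothly over $z=0$. The ratio $|z'|/|z|$ is bounded above and below, so $\partial_jg(0)=1$. Then $|z'|/|z|$ has a limit at $0$, which forces $\partial_lg(0)=0$. Suppose that $g=j+Q+O(|z|^{N+1})$, with $Q$ a homogeneous polynomial of degree $N\geq2$. Then
\[
E=-(\partial_jQ)\log|z|-\frac{jQ}{l^2+j^2}+o(|z|^{N-1}).
\]
Since $E$ is smooth, $\partial_jQ=0$ and $jQ/(l^2+j^2)$ is a polynomial. The first condition gives $Q=cl^N$, and the second gives $c=0$. So $j'-j$ is flat.

By Lemma~\ref{lem:change} we may now assume $z_r'=z_r$. Then $\varphi$ equals translation by $\alpha_0$ on the dense image of $\iota_0$, and hence everywhere.
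\end{proof}

\subsection{The tiling invariant}

To an orbit $O\subset M_0$ with chart $X_J\to M$ attach the parallelotope
\[
Q_O=\sum_{r\in J}[0,1]\,v_r\subset V.
\]
Each face of $Q_O$ corresponds to an orbit of $X_J$, and hence to an orbit $O'\subset M_0$. By Lemma~\ref{lem:unique}, the parallelotope with this labelling of its faces is well defined up to translation, and a face labelled $O'$ is a labelled translate of $Q_{O'}$. Gluing each such face to $Q_{O'}$ by translation gives a finite cell complex $K$. Its vertices are the open orbits. It is connected because $M_0$ is.

\begin{proposition}\label{prop:tiling}
There is a lattice $\Pi\subset V$ such that $K$ is the torus $V/\Pi$, with the cells induced by a $\Pi$-invariant face-to-face tiling of $V$ by parallelotopes.
\end{proposition}

\begin{proof}
Fix an open orbit $C$ and a point $o\in C/T$. For each orbit $O$ and each vertex $\epsilon$ of $Q_O$ labelled $C$, let $\sigma_{O,\epsilon}$ be the relatively open cone spanned by the vectors $(-1)^{\epsilon_r}v_r$. These are the corners of the cells of $K$ at the vertex $C$. We claim that they partition $V$.

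If $\nu\in\sigma_{O,\epsilon}$, then $(s\nu)\cdot o$ converges to a point of $O/T$ as $s\to\infty$. So $\nu$ determines $O$, and the signs of its coefficients then determine $\epsilon$. Thus the cones are disjoint.

Now let $\nu\in V$ be arbitrary. By compactness there are $s_m\to\infty$ such that $(s_m\nu)\cdot o$ converges to a point of some $O/T$. After passing to a subsequence, these points come from a relatively compact subset of the chart centered on $O$, and from one of its open orbits $\epsilon$. That vertex is labelled $C$. By~\eqref{eq:XJ}, such points have the form $\nu'\cdot o$ with $\nu'$ at bounded distance from $\sigma_{O,\epsilon}$. Since $V$ acts freely on $C/T$, the vectors $s_m\nu$ stay at bounded distance from this cone. So $\nu$ lies in its closure, which is a union of cones of the family.

By the claim, $K$ is isomorphic near each vertex, and hence near each point, to an open subset of $V$, by a map that is a translation on each piece of a cell. These local isomorphisms differ by translations. So $V$ acts locally freely and transitively on the compact connected space $K$.
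\end{proof}

We call such a complex a \emph{tiled torus}. Its \emph{zones} are the classes of edges under the equivalence relation generated by being parallel edges of one cell. Let $R$ be the set of zones. By Lemma~\ref{lem:unique}, all edges of a zone $r$ carry equivalent nodal functions. Choose one of them, $z_r$. The edges of the zone are then translates of $[0,1]v_r$, which orients them.

Following de Bruijn~\cite{dB}, we lift the tiling to $\R^R$. Take a vertex as the origin of $V$. Send any other vertex to the element of $\Z^R$ which counts, with signs, the edges of each zone along a path from the origin. This does not depend on the path, since $V$ is simply connected. Extending affinely over the cells embeds $V$ as a subcomplex
\[
\widetilde K\subset\R^R
\]
of the standard cubical complex, with inverse $t\mapsto\sum_rt_rv_r$. The lattice $\Pi$ becomes a subgroup of $\Z^R$ preserving $\widetilde K$. We write $\lambda=(\lambda_r)$ for its elements.

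\begin{definition}\label{def:datum}
A \emph{semiglobal datum} $\mathcal D$ at $b_0\in B$ consists of:
\begin{enumerate}
\item a lattice $\Lambda$ spanned by germs of closed one-forms that are independent at $b_0$, such that the facets of $B$ through $b_0$ have defining functions $I_i\geq0$ with $2\pi\,dI_i$ part of a basis of $\Lambda$;
\item a tiled torus $V/\Pi$, where $V=T^*_{b_0}B/(\Lambda\otimes\R)$;
\item a nodal function $z_r$ for each zone $r$, such that $v_r$ is the edge vector of the zone and the zones of each cell give a unimodular family;
\item a homomorphism $\lambda\mapsto dS_\lambda$ from $\Pi$ to the germs of smooth closed one-forms modulo $\Lambda$.
\end{enumerate}
Its \emph{singular periods} are
\begin{equation}\label{eq:alpha}
\alpha_\lambda=dS_\lambda+\sum_r\lambda_r\,d\psi(z_r)\pmod\Lambda .
\end{equation}
An \emph{equivalence} between two data with the same $\Lambda$, $\Pi$ and $\alpha_\lambda$ is a translation of $V/\Pi$ which matches the tilings and under which the nodal functions are equivalent.
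\end{definition}

\subsection{The model}\label{ss:model}

Take copies $\C^2_c$, $c\in\Z$, of the focus-focus block, with coordinates $(p_c,q_c)$. Glue $\{p_c\neq0\}$ to $\{q_{c+1}\neq0\}$ by
\[
q_{c+1}=1/p_c,\qquad p_{c+1}q_{c+1}=p_cq_c .
\]
This gives a symplectic manifold $\mathcal C$ with a function $z=p_cq_c$ and a $\C^*$-action. Its fiber over $z=0$ is an infinite chain of spheres. For the edges and vertices of $\R$, put $\mathcal C_{[c,c+1]}=\C^2_c$ and $\mathcal C_{\{c\}}=\{q_c\neq0\}\subset\C^2_c$. The shift $\C^2_c\to\C^2_{c+1}$ acts on $\{z\neq0\}$ as translation by $d\psi$.

Let $\mathcal D$ be a semiglobal datum. Let $\mathcal C(\widetilde K)\subset\mathcal C^R$ be the union of the open sets $\prod_r\mathcal C_{\tau_r}$ over all cells $\tau=\prod_r\tau_r$ of $\widetilde K$. Define
\begin{equation}\label{eq:model}
\widetilde X=\frac{\big\{(b,\eta,w,\zeta)\in(T^*U/\Lambda)\times\C^e\times\mathcal C(\widetilde K):\ |w_i|^2=2I_i(b),\ z(\zeta_r)=z_r(b)\big\}}{(S^1)^e\times(\C^*)^R}.
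\end{equation}
Each cell $\tau$ gives an open subset $X_\tau\subset\widetilde X$. If $J$ is the set of edge directions of $\tau$, then normalizing $q=1$ in the factors $r\notin J$ identifies $X_\tau$ with $X_J$. So $\widetilde X$ is a locally standard fibration, except that it is not yet known to be Hausdorff. Let $\lambda\in\Pi$ act on it by the shift of $\mathcal C^R$ by $\lambda$, followed by translation by $dS_\lambda$. We denote this action by $\lambda*\xi$. Over regular values it is translation by $\alpha_\lambda$.

\begin{proposition}\label{prop:model}
For small $U$, the space $\widetilde X/T$ is homeomorphic to $U\times\widetilde K$ over $U$, and $M(\mathcal D)=\widetilde X/\Pi\to U$ is an almost-toric fibration. Its periods at regular values are generated by $\Lambda$ and the $\alpha_\lambda$.
\end{proposition}

\begin{proof}
Assume $|z_r|<1$ on $U$. Complete the $x_i$ to coordinates $(x,h)$. This identifies each $T_b^*U/(\Lambda\otimes\R)$ with $V=\R^k$. Put $v_r(b)=\partial_hj_r(b)$.

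On the part of $\mathcal C$ where $|z|<1$, define a function $t$ by
\[
t=c+\frac12+\frac{|p_c|^2-|q_c|^2}{2(1-|z|^2)}\qquad\text{where }|p_c|,|q_c|\leq1 .
\]
The pair $(z,t)$ identifies the quotient of this part by $S^1$ with $\{|z|<1\}\times\R$. On $\mathcal C_{\{c\}}$ we have $-\log|q_c|=\phi(z,t-c)$, where $\phi$ is continuous, strictly increasing in its second variable, and $\phi(z,0)=0$. For $z\neq0$ it is defined for all $t$, and $\phi(z,t+1)=\phi(z,t)-\log|z|$.

Points of $\widetilde X/T$ are now classes $[b,\nu,t]$ with $\nu\in V$ and $t\in\R^R$, modulo an action of $\R^R$. An element $u\in\R^R$ moves each $t_r$ by the action of $\exp u_r\in\C^*$ and subtracts $\sum u_rv_r(b)$ from $\nu$. Define
\[
\Theta\colon U\times\widetilde K\to\widetilde X/T,\qquad\Theta(b,t)=[b,0,t].
\]

\emph{Step 1: $\Theta$ is a local homeomorphism.} Let $\tau$ be a cell with edge directions $J$. The tangent cone of $\widetilde K$ along $\tau$ is $\R^J\times N_\tau$, where $N_\tau\subset\R^{R\setminus J}$ is a union of coordinate orthants. At $b=b_0$, the map $u\mapsto\sum u_rv_r(b)$ is a bi-Lipschitz homeomorphism from this cone onto $V$. The same holds for nearby $b$, since a small Lipschitz perturbation of the identity of $V$ is a homeomorphism. There are finitely many cells modulo $\Pi$, so one $U$ works for all $\tau$.

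Each point of $X_\tau/T$ therefore has a unique representative with $t_r=\tau_r$ for $r\notin J$ and $\nu=\sum_{r\notin J}u_rv_r(b)$, $u\in N_\tau$. The coordinates $(b,t_J,u)$ identify $X_\tau/T$ with an open subset of $U\times\R^J\times N_\tau$. Consider the open subset of $\widetilde K$ where $t_r$ is interior to $\tau_r$ for $r\in J$ and $|t_r-\tau_r|<\frac12$ for $r\notin J$. On it $\Theta$ keeps $(b,t_J)$ and sets $u_r=\phi(z_r(b),t_r-\tau_r)$, so it is an open embedding. As $\tau$ varies, these subsets cover $\widetilde K$.

\emph{Step 2: $\Theta$ is injective.} Over a regular value $b$, the fiber of $\widetilde X/T$ is $V$, and $\Theta$ is the map
\[
t\longmapsto\sum_r\phi(z_r(b),t_r)\,v_r(b).
\]
This local homeomorphism intertwines the cocompact action of $\Pi$ on $\widetilde K$ with an action by translations. So there is a $\delta>0$ such that every point has a neighborhood mapped homeomorphically onto the $\delta$-ball about its image. The map is therefore a covering, and hence a homeomorphism.

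If two distinct points had the same image under $\Theta$, then disjoint neighborhoods of them would have overlapping open images. The overlap would contain a point over a regular value, which is impossible.

\emph{Step 3: $\Theta$ is surjective.} Fix $b$. The image over $b$ is open and invariant under the shifts by $\Pi$, which commute with $V$. Sufficiently short vectors of $V$ keep a compact fundamental set inside the image, and so they preserve the whole image. Hence the image is $V$-invariant. It also meets every $V$-orbit: in $X_\tau/T$, use $\R^R$ to move $t$ into $\tau$, and then $V$ to make $\nu=0$.

So $\Theta$ is a homeomorphism. Points of $\widetilde X$ in different $T$-orbits are separated in the quotient, and points in the same orbit lie in one Hausdorff open set $X_\tau$. Thus $\widetilde X$ is Hausdorff. Let $t(\xi)\in\widetilde K$ be the coordinate of $\xi\in\widetilde X$ given by $\Theta^{-1}$.

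\emph{Step 4: the action of $\Pi$.} Use the maximum norm on $\R^R$. Choose $C>0$ with $|\partial_hS_\lambda|\leq C|\lambda|$ on $U$. Over $b_0$ all $z_r$ vanish, so no $t_r$ can cross a half-integer under the action of $V$. Thus $V$ changes $t$ by at most $1$ there. By continuity and periodicity, after shrinking $U$, vectors of length at most $4C$ change $t$ by at most $2$. Writing $\partial_hS_\lambda(b)$ as a sum of at most $1+|\lambda|/4$ such vectors gives
\[
|t(\lambda*\xi)-t(\xi)-\lambda|\leq2+|\lambda|/2 .
\]
So the action is proper. It is free because $\Pi$ is torsion-free.

Let every point of $\widetilde K$ lie within distance $D$ of $\Pi$. Choosing $\lambda$ with $|t(\xi)+\lambda|\leq D$ gives $|t(\lambda*\xi)|\leq\frac12|t(\xi)|+\frac32D+2$. By iteration, every $\Pi$-orbit meets $\{|t|\leq3D+5\}$. Hence $M(\mathcal D)\to U$ is proper. Its fibers are connected because $T$ and $\widetilde K$ are. The regular fiber over $b$ is the quotient of $T_b^*U/\Lambda$ by the translations $\alpha_\lambda(b)$, which gives the last assertion.
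\end{proof}

\subsection{The classification of fibers}\label{ss:fibers}

\begin{proof}[Proof of Theorem~\ref{thm:fibers}]
We have attached items (1)--(3) of Definition~\ref{def:datum} to $M$. They suffice to define $\widetilde X$ by~\eqref{eq:model}. Choose a chart $\Psi\colon X_{\{0\}}\to M$ centered on the open orbit of the vertex $0\in\widetilde K$. Since $X_{\{0\}}$ contains all regular fibers of $\widetilde X$, the map $\Psi$ is defined on a dense open set.

We claim that for each cell $\tau$, the map $\Psi$ extends near $b_0$ to a chart $X_\tau\to M$ centered on the orbit of $\tau$. Suppose that this is known for one vertex $c$ of $\tau$. By Lemma~\ref{lem:change} there is a chart $\chi\colon X_\tau\to M$ for that orbit which uses the chosen functions $z_r$. On $X_{\{c\}}$, both $\chi$ and $\Psi$ are charts centered on the same open orbit. By Lemma~\ref{lem:extend}(b) they agree after translating $\chi$. This proves the claim for $\tau$ and its faces. Since $\widetilde K$ is connected, it holds for all cells.

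For $\lambda\in\Pi$, the vertices $0$ and $\lambda$ give the same open orbit of $M_0$. By Lemma~\ref{lem:extend}(b) there is a smooth closed form $dS_\lambda$ such that $\Psi$ is invariant under the shift by $\lambda$ followed by $dS_\lambda$. Equivalently, the form $\alpha_\lambda$ of~\eqref{eq:alpha} acts trivially on the regular fibers of $M$. This condition determines $dS_\lambda$ modulo $\Lambda$, so $\lambda\mapsto dS_\lambda$ is a homomorphism. We have obtained a datum $\mathcal D$.

There are finitely many cells modulo $\Pi$, so $\Psi$ extends over one $U$ to a morphism $M(\mathcal D)\to M|_U$. This is a proper local diffeomorphism, and hence a covering. It induces a bijection on the orbits over $b_0$, and it is injective on open orbits by Lemma~\ref{lem:periods}(c). So it has degree one and is an isomorphism.

Replacing the $z_r$ by equivalent functions changes $\sum\lambda_r\,d\psi(z_r)$ only by a smooth form. For flat changes this is~\eqref{eq:flat}. Changing the sign of $l_r$ has no effect. Replacing $z_r$ by $-z_r$ reverses $\lambda_r$, and $d\psi(-z)=-d\psi(z)\pm\pi\,dl$. Modulo $\Lambda$, the form $\alpha_\lambda$ is the only period over the regular values which differs from this sum by a smooth form. So $\alpha_\lambda$, and with it the equivalence class of $\mathcal D$, is an invariant of $M$.

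If two fibrations have equivalent data, we can use corresponding base vertices and the same functions $z_r$ for both. Then both are isomorphic to the same model.

Finally, let $\mathcal D$ be any datum. The open orbits of $M(\mathcal D)$ have stabilizer $\Lambda+\sum\R\,dI_i$, so its lattice of smooth periods is $\Lambda$ by Lemma~\ref{lem:periods}(b),(c). Its orbits over $b_0$ are the cells of $\widetilde K/\Pi$, with the $X_\tau$ as charts, and its singular periods are the $\alpha_\lambda$. So its datum is $\mathcal D$.
\end{proof}

\begin{remark}\label{rmk:aut}
The proof shows that every equivalence of data is induced by an isomorphism. By Lemma~\ref{lem:extend}(b) and density, an automorphism germ which preserves every orbit of $M_0$ is translation by a smooth closed one-form.
\end{remark}

\begin{example}
Every tiled torus $V/\Pi$ occurs. Take $B=\R^R\times V^*$ with coordinates $(x,h)$, and put $\Lambda=\sum2\pi\Z\,dx_r$, $l_r=x_r$, $j_r=\langle v_r,h\rangle$ and $S_\lambda=0$.

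For an example in dimension eight, take $B=\C^2$ with coordinates $z_1,z_2$. Put $z_3=-z_1-z_2$ and $\Lambda=2\pi\Z\,dl_1+2\pi\Z\,dl_2$. The three parallelograms spanned by pairs of $v_1,v_2,v_3$ form a hexagon, which tiles the plane under the lattice generated by the differences $v_r-v_s$. The fiber has three points of rank zero. Near them the critical values are the three different sets $\{z_rz_s=0\}$, so the non-splitting condition fails.
\end{example}

Call a family of data $(\mathcal D_b)_{b\in B}$ \emph{coherent} if each model $M(\mathcal D_b)$ has a datum equivalent to $\mathcal D_{b'}$ at all $b'$ near $b$. Automorphisms act by translations on regular fibers. So the automorphism sheaves of the models are abelian and glue canonically to a sheaf $\mathcal A_{\mathcal D}$. Theorem~\ref{thm:fibers} and Lemma~\ref{lem:glue} now give the following.

\begin{corollary}\label{cor:global}
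A family of data comes from an almost-toric fibration over $B$ if and only if it is coherent and its obstruction class in $H^2(B,\mathcal A_{\mathcal D})$ vanishes. The isomorphism classes of such fibrations then form a torsor under $H^1(B,\mathcal A_{\mathcal D})$.
\end{corollary}

\section{Semitoric systems}\label{sec:semitoric}

\begin{definition}
A \emph{semitoric system} is an integrable system $F=(L,H)\colon M\to\R^{n-1}\times\R$ on a connected symplectic $2n$-manifold such that:
\begin{enumerate}
\item $L$ is proper and generates an effective action of $T=(\R/2\pi\Z)^{n-1}$;
\item every singular point of $F$ is non-degenerate, without hyperbolic components.
\end{enumerate}
An \emph{isomorphism} is a symplectomorphism $\varphi$ with $F'\circ\varphi=\varrho\circ F$, where $\varrho(x,h)=(x,\varrho_n(x,h))$ is a diffeomorphism of the images and $\partial_h\varrho_n>0$.
\end{definition}

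We use two known results. First, $\Delta=L(M)$ is convex, the fibers of $L$ are connected, and $L\colon M\to\Delta$ is open~\cite{LMTW,BK}. Second, the fibers of $F$ are connected~\cite{ST}. So $F$ is an almost-toric fibration over
\[
B=F(M)=\{(x,h):x\in\Delta,\ h_-(x)\leq h\leq h_+(x)\},
\]
where $h_\pm$ are continuous. Both $B$ and its open subset $B^\circ=\{h_-<h<h_+\}$ are homeomorphic to convex sets, as we will see. For now we note that $B$ retracts vertically onto a copy of $\Delta$, so it is contractible.

Let $\Aff$ be the group of functions $\langle m,x\rangle+c$ with $m\in\Z^{n-1}$ and $c\in\R$. Put $\Lambda_L=2\pi\,d(\Aff)$.

\subsection{The focus-focus locus}

Let $\Gamma\subset B$ be the image of the points with a focus-focus block. Since the action is effective, $\Lambda_L$ is a primitive sublattice of the period lattice at every $b\in B$. So $k\leq1$ in Theorem~\ref{thm:fibers}, and there are two cases.

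If $b\notin\Gamma$, then $k=0$. The periods are generated by $\Lambda_L$ and one form $2\pi\,dA^b$ with $\partial_hA^b>0$.

If $b\in\Gamma$, then $k=1$ and the smooth periods are $\Lambda_L$. The functions $I_i$ and $l_r$ lie in $\Aff$. In particular $b\in B^\circ$, so $B$ coincides with $\Delta\times\R$ near $b$. The tiled torus is a subdivided circle whose edges are the focus-focus orbits, and each of these is a single $T$-orbit. We normalize $\partial_hj_r>0$. Then $\Pi$ is generated by $(1,\dots,1)$, and the corresponding singular period is $2\pi\,dA^b$, where
\begin{equation}\label{eq:localaction}
2\pi A^b=S+\sum_r\psi(z_r),\qquad S\text{ smooth}.
\end{equation}

In both cases the germ $A^b$ is continuous, strictly increasing in $h$, and well defined modulo $\Aff$. We call it a \emph{local action}.

From now on, $R$ denotes the set of connected components of the space of focus-focus orbits. Along a component $r$, the function $l_r\in\Aff$ is constant up to sign. Put $W_r=\Delta\cap\{l_r=0\}$, and call it a \emph{wall}. The map from the component to $W_r$ is proper, and it is a local homeomorphism because $\partial_hj_r>0$. Since $W_r$ is convex, it is a homeomorphism. So the component maps bijectively onto a graph $\Gamma_r\subset B^\circ$ over $W_r$, which we call a \emph{sheet}. The walls form a locally finite family because $L$ is proper. For $b\in B$, put
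\[
R_b=\{r:b\in\Gamma_r\},\qquad R_b^-=\{r:\Gamma_r\text{ has a point vertically and strictly below }b\}.
\]

\subsection{The polytope invariant}

\begin{lemma}\label{lem:action}
There is a continuous function $A$ on $B$, unique modulo $\Aff$, such that $A+\sum_{r\in R_b^-}l_r^+$ is a local action at every $b\in B$.
\end{lemma}

\begin{proof}
Let $b'$ be close to $b$. By~\eqref{eq:kink} and the description of the periods in Proposition~\ref{prop:model},
\begin{equation}\label{eq:transport}
A^{b'}\equiv A^b+\sum_{r\in R_b\cap R^-_{b'}}l_r^+\pmod\Aff .
\end{equation}
We have $R^-_{b'}\subset R_b\cup R_b^-$. If $r\in R_b^-\setminus R_{b'}^-$, then $l_r(b')\neq0$, so $l_r^+$ agrees near $b'$ with an element of $\Aff$. Therefore the germs $A^b-\sum_{r\in R_b^-}l_r^+$ form a locally constant $\Aff$-torsor over $B$. It has a section because $B$ is contractible.
\end{proof}

The signs of the $l_r$ do not matter here, since $l^+-(-l)^+=l$. The map $(x,A)$ is a homeomorphism from $B$ onto a closed set $P\subset\R^{n-1}\times\R$, with coordinates $(x,a)$. For $n=2$, this is the polygon of~\cite{V07} with all cuts directed upwards.

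A set is \emph{Delzant} at a point if it coincides nearby with $\{I_1,\dots,I_e\geq0\}$, where the $I_i$ are affine functions vanishing at the point whose linear parts are part of a basis of the integer lattice.

\begin{definition}\label{def:polytope}
A \emph{semitoric polytope} is a closed convex set
\[
P=\{(x,a):x\in\Delta,\ a_-(x)\leq a\leq a_+(x)\}\subset\R^{n-1}\times\R
\]
on which $x$ is proper, together with a family $(\pm l_r)_{r\in R}$ in $\Aff$ whose walls $W_r=\Delta\cap\{l_r=0\}$ are nonempty and locally finite. Repetitions are allowed. We require:
\begin{enumerate}
\item[(P1)] If $x\in W_r$, then $a_-(x)<a_+(x)$ and $\Delta$ is Delzant at $x$. Moreover, $dl_r$ and the primitive conormals of the facets of $\Delta$ through $x$ are together part of a basis of $\Z^{n-1}$.
\item[(P2)] $P$ is Delzant at every point, except at the points $(x_0,a_+(x_0))$ with $x_0$ on a wall. There it becomes Delzant after the shear $a\mapsto a+\sum_{r:\,x_0\in W_r}l_r^+(x)$.
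\end{enumerate}
\end{definition}

The set $P$ of a semitoric system satisfies these conditions. Condition (P1) is unimodularity. Condition (P2) follows from Lemma~\ref{lem:periods}(b), since $(x,A^b)$ are action coordinates at $b\notin\Gamma$, and $P$ is locally $\Delta\times\R$ over $B^\circ$. At a top point over a wall, $a_+$ is locally a concave function minus $\sum l_r^+$, so it is concave. Thus $P$ is closed, connected and locally convex. It is therefore convex, by the Tietze--Nakajima theorem~\cite{BK}.

We identify $B$ with $P$. Then $B^\circ$ is the convex set $\{a_-<a<a_+\}$.

\subsection{The height invariant}

The sheet $\Gamma_r\subset P$ is the graph of a continuous function $\mathsf h_r\colon W_r\to\R$ with $a_-<\mathsf h_r<a_+$. These functions form the height invariant. They determine the sets $R_b$ and $R_b^-$, and hence the functions
\[
a_b=a+\sum_{r\in R_b^-}l_r^+ .
\]

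\subsection{The Taylor series and twisting index invariants}

\begin{definition}\label{def:nodal}
Let a semitoric polytope and continuous heights $a_-<\mathsf h_r<a_+$ be given. \emph{Nodal coordinates} are germs along the sheets $\Gamma_r$ of continuous functions $j_r$ on $P$ such that:
\begin{enumerate}
\item $j_r$ vanishes on $\Gamma_r$ and is strictly increasing in $a$;
\item near each $b\in\Gamma_r$, the functions $j_s$ for $s\in R_b$, and the function
\begin{equation}\label{eq:Sb}
S_b=2\pi a_b-\sum_{s\in R_b}\psi(\ii l_s-j_s),
\end{equation}
are smooth functions of $(x,j_r)$.
\end{enumerate}
Two choices are \emph{equivalent} if each $j_r'-j_r$ is a smooth function of $(x,j_r)$ which is flat along $W_r\times\{0\}$.
\end{definition}

For a semitoric system, Lemma~\ref{lem:unique} shows that the local functions $j_r$ along $\Gamma_r$ differ by flat functions. A partition of unity patches them into one function $j_r$. By~\eqref{eq:localaction}, \eqref{eq:flat} and Lemma~\ref{lem:action}, this gives nodal coordinates. Their equivalence class is the \emph{Taylor series invariant}. The next proposition explains the name. Its hypothesis always holds for $n=2$.

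\begin{proposition}\label{prop:series}
Suppose that any two sheets are equal or disjoint. Fix $r$, put $l=l_r$ and $j=j_r$, and let $s$ run over the indices with $\Gamma_s=\Gamma_r$. Write
\begin{equation}\label{eq:series}
j_s=g_s(x,j),\qquad2\pi a=S(x,j)+\sum_s\psi\big(\ii l-g_s(x,j)\big).
\end{equation}
Equivalence classes of nodal coordinates along $\Gamma_r$ correspond bijectively to the tuples $(S,g_s)$ modulo smooth functions flat along $W_r\times\{0\}$. The only constraints are these:
\begin{itemize}
\item the $g_s$ are smooth, $g_r=j$, and $S+2\pi(a_b-a)$ is smooth near each $b\in\Gamma_r$;
\item on $W_r\times\{0\}$ one has $g_s=0$, $\partial_jg_s>0$ and $S=2\pi\mathsf h_r$.
\end{itemize}
\end{proposition}

\begin{proof}
Note that $a_b-a$ is a given piecewise linear function of $x$. For any such tuple, the $j$-derivative of the expression for $2\pi a$ in~\eqref{eq:series} tends to $+\infty$ at $W_r\times\{0\}$. So the equation can be solved for $j$, and this gives nodal coordinates. By~\eqref{eq:flat}, equivalent coordinates give tuples which differ by flat functions.

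Conversely, suppose that the tuples of $(j_s)$ and $(j_s')$ differ by flat functions. Replacing $j_s'$ by the equivalent function $g_s(x,j')$, we may assume $g_s'=g_s$. Let $u=S'-S$ and
\[
E_t=S+tu+\sum_s\psi(\ii l-g_s),\qquad0\leq t\leq1 .
\]
The function $1/\partial_jE_t$ is smooth off $W_r\times\{0\}$, with derivatives bounded by powers of $1/|z|$. So the vector field $-(u/\partial_jE_t)\,\partial_j$ is smooth and flat. Its time-one map $\varrho$ differs from the identity by a flat function and satisfies $E_1\circ\varrho=E_0$. By monotonicity, $(x,j')=\varrho(x,j)$. Hence the two choices are equivalent.
\end{proof}

Suppose that the sheets are pairwise disjoint. Then nodal coordinates exist exactly when $\mathsf h_r+\sum_{s\in R_b^-}l_s^+$ is smooth on $W_r$ near each $b\in\Gamma_r$. By Borel's lemma, their classes form an affine space over the series
\[
\sum_{\mu+\nu\geq1}c_{\mu\nu}\,l^\mu j^\nu,\qquad c_{\mu\nu}\in C^\infty(W_r).
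\]

\begin{remark}
A neighborhood of a fiber determines $S$ only modulo $2\pi\Aff$, while the polytope selects one representative. The multiple of $2\pi l$ fixed by this choice is the \emph{twisting index}. For $n=2$ this is its description as a difference of Taylor series in~\cite[Theorem~1.1]{AHP}, up to the normalization of the logarithm. As in~\cite{PPT}, we keep it inside the series.
\end{remark}

\subsection{The linking invariant}

Over $B^\circ$ the elliptic functions lie in $\Aff$. So by Proposition~\ref{prop:model}, $M/T$ is a topological circle bundle over $B^\circ$, oriented by the flow of $H$. Since $B^\circ$ is contractible, its universal cover is a bundle of oriented lines with deck group $\Z$.

The focus-focus orbits of the component $r$ form a section of the circle bundle over the contractible set $\Gamma_r$. Choose a lift $\gamma_{r,0}$, and let $\gamma_{r,m}$ be its $m$-th translate in the positive direction. For $r\neq s$ and $b\in\Gamma_r\cap\Gamma_s$, put
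\[
\kappa_{rs}(b)=m+\tfrac12\qquad\text{if}\qquad\gamma_{r,m}(b)<\gamma_{s,0}(b)<\gamma_{r,m+1}(b).
\]
These functions are locally constant. If the line is parametrized so that the deck group acts by integer translations, then $\kappa_{rs}=\lfloor\gamma_{s,0}-\gamma_{r,0}\rfloor+\frac12$. Hence, for distinct indices and wherever the terms are defined,
\begin{equation}\label{eq:kappa}
\kappa_{rs}+\kappa_{sr}=0,\qquad\kappa_{rs}+\kappa_{st}+\kappa_{tr}=\pm\tfrac12 .
\end{equation}
The sign records the cyclic order of the three orbits. Other lifts change $\kappa_{rs}$ to $\kappa_{rs}+n_s-n_r$ with $n_r\in\Z$. The class $[\kappa]$ modulo these changes is the \emph{linking invariant}.

Conversely, let half-integer valued functions $\kappa_{rs}$ satisfy~\eqref{eq:kappa}, and put $\kappa_{rr}=0$. Define a relation on $R_b\times\Z$ by
\begin{equation}\label{eq:order}
(r,m)<(s,m')\iff m-m'<\kappa_{rs}(b).
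\end{equation}
It is a total order. For three distinct indices, transitivity follows from $m-m''\leq\kappa_{rs}+\kappa_{st}-1<\kappa_{rt}$, and the other cases are immediate. Exactly one element of $\{s\}\times\Z$ lies between $(r,0)$ and $(r,1)$ for each $s\neq r$. So the ordered set is isomorphic to $\Z$, and it induces a cyclic order on $R_b$. At a single point, \eqref{eq:kappa} is Shi's description of the alcoves of type $A$~\cite{Sh}.

\subsection{The classification}\label{ss:classification}

\begin{definition}\label{def:list}
A \emph{list of semitoric ingredients} consists of:
\begin{enumerate}
\item a semitoric polytope (Definition~\ref{def:polytope});
\item continuous functions $\mathsf h_r\colon W_r\to\R$ with $a_-<\mathsf h_r<a_+$;
\item an equivalence class of nodal coordinates (Definition~\ref{def:nodal});
\item a class $[\kappa]$ of locally constant functions $\kappa_{rs}\colon\Gamma_r\cap\Gamma_s\to\Z+\frac12$ satisfying~\eqref{eq:kappa}.
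\end{enumerate}
Two lists are identified if they differ by a relabelling of $R$ and a shear $a\mapsto a+\ell(x)$ with $\ell\in\Aff$.
\end{definition}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The constructions above use only the fibration, the functions $x$ and the direction of increasing $h$. So isomorphic systems have the same list. Now fix a list and a representative $\kappa$. We show that it comes from exactly one system.

\emph{Step 1: the base.} Give $P$ the charts $(x,j_r)$ near $b\in\Gamma_r$ and $(x,a_b)$ near $b\notin\Gamma$. Their images are corners, by (P1) and (P2). The functions $a_b$ satisfy the relation~\eqref{eq:transport}. Let $b\in\Gamma_r$, and let $b'\notin\Gamma$ be close to it. By~\eqref{eq:Sb} and~\eqref{eq:kink}, $a_{b'}$ is a smooth function of $(x,j_r)$ near $b'$. Its $j_r$-derivative is positive because the logarithmic terms dominate. The other transitions are smooth by definition. So $P$ becomes a manifold with corners $B$, which depends only on the class of the nodal coordinates. For the list of a system, this is the original smooth structure.

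Each $b\in B$ now carries a semiglobal datum $\mathcal D_b$. Off $\Gamma$, it is the lattice $\Lambda_L+2\pi\Z\,da_b$. On $\Gamma$, it consists of the lattice $\Lambda_L$, the nodal functions $\ii l_r-j_r$ for $r\in R_b$, the circle tiled by their vectors $v_r$ in the cyclic order given by $\kappa$, and the form $dS_b$. The conditions of Definition~\ref{def:datum} follow from (P1) and (P2).

\emph{Step 2: local realizations.} A \emph{realization} over an open set $U\subset B$ is an almost-toric fibration with a locally constant labelling of its focus-focus points by $R$, whose labelled datum at each $b\in U$ is $\mathcal D_b$.

The model $M(\mathcal D_b)$ is a realization near $b$. Indeed, at a nearby point $b'$ its focus-focus orbits are those of $R_{b'}\subset R_b$, with the prescribed nodal functions. Their cyclic order is the induced one, by Proposition~\ref{prop:model}, and this is the prescribed order because $\kappa$ is locally constant. The periods are correct by~\eqref{eq:transport}.

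By Theorem~\ref{thm:fibers} and Remark~\ref{rmk:aut}, any two realizations are locally isomorphic, and their automorphism sheaf $\mathcal A$ is the sheaf of closed one-forms modulo periods. Let $\mathcal G=C^\infty/2\pi\Aff$ be the sheaf of closed one-forms modulo $\Lambda_L$. There is an exact sequence
\[
0\to\Z_{B\setminus\Gamma}\to\mathcal G\to\mathcal A\to0,
\]
where the first sheaf is extended by zero and is generated by the forms $2\pi\,da_b$.

Let $U$ be $B$ or $B^\circ$. Both are contractible and contain $\Gamma$. Since $C^\infty$ is fine and $\Aff$ is constant, $H^q(U,\mathcal G)=0$ for $q\geq1$. Therefore
\begin{equation}\label{eq:cohomology}
H^q(U,\mathcal A)\cong H^{q+1}(U,\Z_{U\setminus\Gamma})\cong H^q(\Gamma;\Z),\qquad q\geq1,
\end{equation}
compatibly with restriction from $B$ to $B^\circ$. By Lemma~\ref{lem:glue}, restriction is a bijection between the isomorphism classes of realizations over $B$ and over $B^\circ$.

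\emph{Step 3: unrolling.} An \emph{unrolled realization} over $U\subset B^\circ$ is a realization $M$ with two further pieces of data. The first is a $\Z$-covering of $M/T$ which restricts to the universal cover of each oriented circle. The second is a locally constant labelling of the lifted focus-focus orbits by $R\times\Z$, compatible with the labels in $R$ and with the deck group, whose order on each line is~\eqref{eq:order}.

Unrolled realizations exist locally, because the order~\eqref{eq:order} induces the prescribed cyclic order and is locally constant. Any two are locally isomorphic. To see this at $b\in\Gamma$, lift an isomorphism of realizations so that it preserves one label $(r,0)$. It then preserves all labels, because it preserves the order.

A closed one-form $\alpha$ acts on an unrolled realization by lifting the isotopy of translations $s\alpha$, $0\leq s\leq1$. The lattice $\Lambda_L$ acts trivially. Off $\Gamma$, the period $2\pi\,da_b$ acts as the generator of the deck group. On $\Gamma$, no nontrivial deck transformation preserves the labels. So the automorphism sheaf is exactly $\mathcal G$. Its cohomology on $B^\circ$ vanishes in degrees $1$ and $2$. By Lemma~\ref{lem:glue}, there is exactly one unrolled realization over $B^\circ$, up to isomorphism.

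\emph{Step 4: uniqueness.} Two systems with the given list are realizations over $B$. For suitable lifts $\gamma_{r,0}$, both have the linking functions $\kappa$, so both are unrolled realizations over $B^\circ$. They are isomorphic over $B^\circ$ by Step~3, and hence over $B$ by Step~2. The induced map of the momentum images is $(x,A')^{-1}\circ(x,A)$. By Step~1 it is a diffeomorphism. It preserves $x$ and is increasing in $h$, so the systems are isomorphic.

\emph{Step 5: existence.} By Steps~2 and~3, there is a realization $M\to B$ with the linking functions $\kappa$. It remains to choose $H$. For $x_0\in\Delta$, the points of $B$ over $x_0$ form a compact segment, possibly a point. Choose a smooth function on $B$ with positive vertical derivative along that segment. By properness, the derivative is positive over a neighborhood of $x_0$. A partition of unity in $x$ patches these functions into a function $h$ with positive vertical derivative everywhere.

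Then $(x,h)$ embeds $B$ in $\R^n$. Let $(L,H)$ be its pullback to $M$. The manifold $M$ is connected and $L$ is proper. Since $\Lambda_L$ is primitive in the periods, $L$ generates an effective $T$-action. All singular points are standard. So $(L,H)$ is semitoric, and by construction it has the given list.
\end{proof}

\section{A family with two focus-focus sheets}\label{sec:family}

\begin{proof}[Proof of Theorem~\ref{thm:linking}]
The fixed data determine $B$ and all the $\mathcal D_b$. An isomorphism between two systems with these data induces a shear preserving $P$, which must be the identity. So the label-preserving isomorphism classes of systems are the isomorphism classes of realizations over $B$. The first assertion now follows from Lemma~\ref{lem:glue} and~\eqref{eq:cohomology}.

For the second assertion, let $n=3$, $R=\{1,2\}$, $l_1=l_2=x_1$, and
\[
P=\{|x_1|\leq1,\ |x_2|\leq1,\ 0\leq a\leq2-|x_1|\}.
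\]
The shear $a\mapsto a+2x_1^+$ turns the roof into the plane $a=2+x_1$. So $P$ is a compact semitoric polytope. Put $u=(x_2^2-\frac14)/10$. For $|x_1|,|h|<\frac14$, the formula
\[
2\pi(a-1)=\psi(\ii x_1-h)+\psi(\ii x_1-h+u)
\]
gives $a$ as a strictly increasing function of $h$, with values strictly between the floor and the roof of $P$. It therefore defines $h$ as a function on an open subset of $P$. Put $j_1=h$, $j_2=h-u$ and $\Gamma_r=\{x_1=j_r=0\}$. By~\eqref{eq:kink}, these are nodal coordinates.

The two sheets are arcs, which meet exactly at the two points $b_\pm$ with $x_2=\pm\frac12$. The values $\kappa_{12}(b_\pm)$ are arbitrary half-integers, defined up to a common integer shift. So the linking invariant is the integer
\[
N=\kappa_{12}(b_+)-\kappa_{12}(b_-).
\]
It counts the turns of one focus-focus orbit relative to the other between the two crossings. By Theorem~\ref{thm:main}, each $N\in\Z$ is realized by a compact six dimensional system. Since $\Gamma_1\neq\Gamma_2$, no relabelling identifies two of these lists. So the systems are pairwise non-isomorphic.

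A set with two elements has only one cyclic order, so all these systems realize the same data $\mathcal D_b$. The local isomorphisms between two of them form an $\mathcal A$-torsor. On $\Gamma$ we have $\mathcal A=\mathcal G$, and hence $H^1(\Gamma,\mathcal A|_\Gamma)\cong H^2(\Gamma;\Aff)$. This group vanishes because $\Gamma$ is a finite graph. So the torsor has a section over $\Gamma$, and therefore over a neighborhood of $\Gamma$.
\end{proof}

\end{document}
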